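# Non-isomorphic automorphisms with isomorphic Cartesian squares: a negative answer to Thouvenot's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thouvenot asked whether ergodic automorphisms with isomorphic Cartesian squares must be isomorphic. We show that they need not be, even if they are mixing of all orders. More generally, every countable commutative semigroup can be realized by weakly mixing automorphisms under the Cartesian product. The starting point is Ryzhikov's method of prescribing weak limits on an infinite rank-one transformation and transferring them to a Gaussian system.

## 1. The problem and the results

An *automorphism* is an invertible measure-preserving transformation of a standard probability space. We write $T^{\times n}$ for its $n$-th Cartesian power.

> **Thouvenot's problem** (see [5]). If $S,T$ are ergodic and $S\times S\cong T\times T$, must $S\cong T$?

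### Previous results

The results known to me are all affirmative answers under extra hypotheses.

- For Bernoulli shifts, the answer is yes by Ornstein's theory.
- Ryzhikov [2] proved that it is yes for a generic automorphism.
- Ryzhikov and Troitskaya [3] proved it when suitable polynomials in $T$ are weak limits of powers of $T$.
- Kułaga [4] and Ryzhikov [5] proved analogues for flows with integral weak limits.

I know of no earlier ergodic counterexample. This account and the references are from memory.

### New results

Fix any infinite set $M\subset\mathbb N$ of density zero. Consider two classes:

- $\mathcal R_M$, the rigid automorphisms that mix along $M$;
- $\mathcal M$, the zero-entropy automorphisms that are mixing of all orders.

Both consist of weakly mixing automorphisms. The source paper [1] proves that $\mathcal R_M$ has nontrivial members.

**Theorem A.** *Each of $\mathcal R_M$ and $\mathcal M$ contains continuum many pairwise non-isomorphic automorphisms whose Cartesian squares are all isomorphic. In $\mathcal R_M$ they can be chosen so that no two are spectrally isomorphic and none is a factor of another.*

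**Theorem B.** *Let $(\Sigma,+)$ be any countable commutative semigroup. Each of $\mathcal R_M$ and $\mathcal M$ contains pairwise non-isomorphic automorphisms $(T_s)_{s\in\Sigma}$ such that*
$$T_s\times T_t\cong T_{s+t}\qquad(s,t\in\Sigma).$$

**Corollary.** *Let $d\ge2$. In each of the two classes there are:*

1. *$T$ with $T\cong T\times T\times T$ but $T\not\cong T\times T$;*
2. *$S,T$ with $S^{\times n}\cong T^{\times n}$ exactly when $d$ divides $n$;*
3. *$S,T$ with $S^{\times n}\cong T^{\times n}$ exactly when $n\ge d$.*

For (1), apply Theorem B to $1\in\mathbb Z/2$. For (2), use $0,1\in\mathbb Z/d$. For (3), use the elements $1,d$ of $\{1,\dots,d\}$ with the operation $\min(s+t,d)$.

Section 7 gives the same isomorphisms and non-isomorphisms for flows.

### Method and credit

A *Euclidean group* will mean a countable additive subgroup of a real Hilbert space. It need not be discrete. Write $A\simeq B$ if there is a norm-preserving group isomorphism, and $A\oplus B$ for the orthogonal sum. Both theorems rest on the following result.

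**Theorem C.** *For each of the two classes, one can assign to every Euclidean group $A$ an automorphism $T_A$ in that class so that*
$$T_{A\oplus B}\cong T_A\times T_B,\qquad\quad T_A\cong T_B\iff A\simeq B.$$

The simplest counterexample to Thouvenot's problem is then $T_{\mathbb Q}$ and $T_{\sqrt2\mathbb Q}$. Indeed, $\sqrt2\mathbb Q$ has no vector of length one, whereas $(x,y)\mapsto\big(\frac{x+y}{\sqrt2},\frac{x-y}{\sqrt2}\big)$ gives
$$\mathbb Q\oplus\mathbb Q\simeq\sqrt2\mathbb Q\oplus\sqrt2\mathbb Q.\tag{1}$$

The idea taken from [1] is to use an infinite rank-one transformation with all spacers over the last column. Its correlations can be computed exactly, and its weak limits pass to the Gaussian suspension. We use the long spacer blocks to support a cocycle. Along suitable rigidity times of the base, the powers of the resulting extension converge to an operator that records the length of every element of $A$.

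Circle extensions by Gaussian cocycles were studied by Lemańczyk, Lesigne and Skrenty [6]. Theorem B also uses Ketonen's theorem on Boolean algebras [7], together with an argument in the spirit of the Eichler–Kneser decomposition of lattices.

## 2. The automorphisms $T_A$

We use the standard Gaussian construction. A separable real Hilbert space $\mathcal H$ determines a standard probability space generated by centered jointly Gaussian variables $W(v)$, linear in $v\in\mathcal H$, with $\mathbb E\,W(v)W(w)=\langle v,w\rangle$. The functions $e^{iW(v)}$ span a dense subspace of $L^2$. Orthogonal isomorphisms induce isomorphisms of probability spaces, and orthogonal sums correspond to products.

Fix an orthogonal operator $U$ on a separable real Hilbert space $H$, and a vector $f\in H$. Put
$$f_n=f+Uf+\dots+U^{n-1}f.$$

Let $A$ be a Euclidean group, with norm $|\cdot|$ and closed linear span $K_A$. Let $\Omega_A$ be the Gaussian space of $H\otimes K_A$. We also write $U$ for $U\otimes I$. The Gaussian automorphism $G_A$ is defined by $W(v)\circ G_A=W(Uv)$.

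Let $\widehat A$ be the compact dual of the abstract countable group $A$, with Haar measure. Since $A$ is countable, for almost every $\omega$ the map
$$\varphi(\omega):a\mapsto e^{iW(f\otimes a)(\omega)}$$
is a character of $A$. Define
$$T_A(\omega,z)=(G_A\omega,\ \varphi(\omega)z)\qquad\text{on }\Omega_A\times\widehat A.$$

Put $\chi_a(\omega,z)=z(a)$ and $\mathcal L_a=L^2(\Omega_A)\chi_a$. Then
$$L^2(\Omega_A\times\widehat A)=\bigoplus_{a\in A}\mathcal L_a$$
is an orthogonal decomposition into invariant subspaces. The functions $E(v,a)=e^{iW(v)}\chi_a$ span a dense subspace of $\mathcal L_a$, and
$$E(v,a)\circ T_A^n=E(U^nv+f_n\otimes a,\ a).\tag{2}$$
Consequently
$$\big\langle E(v,a)\circ T_A^n,\ E(w,a)\big\rangle=\exp\Big(-\tfrac12\|U^nv-w+f_n\otimes a\|^2\Big).\tag{3}$$

**Lemma 1.** *We have $T_{A\oplus B}\cong T_A\times T_B$. If $A\simeq B$, then $T_A\cong T_B$. These isomorphisms do not depend on $U$ or $f$.*

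*Proof.* The natural identifications $\Omega_{A\oplus B}=\Omega_A\times\Omega_B$ and $\widehat{A\oplus B}=\widehat A\times\widehat B$ give the first assertion.

A norm-preserving isomorphism $\theta:A\to B$ preserves inner products, by polarization. It therefore extends to an orthogonal isomorphism $K_A\to K_B$. The induced isomorphisms of the Gaussian spaces and the dual groups send $E(v,a)$ to $E((I\otimes\theta)v,\theta a)$. By (2), this intertwines $T_A$ and $T_B$. ∎

**Lemma 2.** *If $U^n\to0$ weakly and $\|f_n\|\to\infty$ along a sequence, then every $T_A$ mixes along that sequence.*

*Proof.* For $a\ne0$, expression (3) tends to zero. For $a=0$, it tends to $e^{-\|v\|^2/2}e^{-\|w\|^2/2}$, the product of the integrals. ∎

We identify an isomorphism $T_A\cong T_B$ with the induced unitary operator
$$\Phi:L^2(\Omega_A\times\widehat A)\to L^2(\Omega_B\times\widehat B).$$

**Lemma 3.** *Suppose that $T_B$ is ergodic and $\Phi L^2(\Omega_A)=L^2(\Omega_B)$. Then there are a group isomorphism $\theta:A\to B$ and functions $u_a$ of modulus one on $\Omega_B$ such that $\Phi\chi_a=u_a\chi_{\theta a}$.*

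*Proof.* The function $\psi=\Phi\chi_a$ has modulus one. It satisfies $\psi\circ T_B=c\psi$, where $c=\Phi e^{iW(f\otimes a)}$ is a function of modulus one on $\Omega_B$.

Both composition with $T_B$ and multiplication by $c$ preserve each $\mathcal L_b$. So each component $\psi_b\in\mathcal L_b$ of $\psi$ satisfies the same equation. Hence $\psi_b\overline\psi$ is invariant, and therefore constant. The components are thus mutually orthogonal scalar multiples of $\psi$, so exactly one is nonzero. This defines $\theta a$ and $u_a$.

Since $\Phi$ is multiplicative, $\theta$ is a homomorphism and $\Phi\mathcal L_a=\mathcal L_{\theta a}$. Since $\Phi$ is unitary, $\theta$ is bijective. ∎

It remains to choose $(U,f)$ so that Lemma 3 applies to every isomorphism and $\theta$ preserves lengths.

## 3. The rank-one construction: Theorem C for $\mathcal R_M$

**Proposition 4.** *There are $U,f$ and sequences $h_j,n_j\to\infty$ such that:*

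1. *$U^{h_j}\to I$ strongly and $\|f_{h_j}\|\to0$;*
2. *$U^{n_j}\to I$ strongly, $\|f_{n_j}\|\to1$, and $f_{n_j}\to0$ weakly;*
3. *$U^m\to0$ weakly and $\|f_m\|\to\infty$ as $m\to\infty$ in $M$.*

*Proof.* **The transformation.** Start with a tower of height $h_1=1$. Put $r_j=2j^2$ and $L_j=r_jh_j$. To obtain tower $j+1$, cut tower $j$ into $r_j$ equal columns, stack them, and add $s_j=h_{j+1}-L_j$ spacer levels on top. Choose $h_{j+1}$ so that
$$s_j\ge4^{j+2}L_j^2\tag{4}$$
and
$$ch_{j+1}+d\notin M\quad\text{for all integers }1\le c<r_{j+1},\ |d|<L_j.\tag{5}$$
This is possible because each of the finitely many pairs $(c,d)$ excludes a set of values of $h_{j+1}$ of density zero. Note that $h_{j+1}\ge2L_j$.

Let $R$ be the resulting invertible transformation of an infinite measure space. Let $H$ be its real $L^2$ space, and put $U\xi=\xi\circ R^{-1}$.

Let $e_{j,i}$, for $0\le i<h_j$, be the normalized indicators of the levels of tower $j$, and let $H_j$ be their span. The spaces $H_j$ increase and have dense union. We have
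$$e_{j,i}=r_j^{-1/2}\sum_{c=0}^{r_j-1}e_{j+1,\,i+ch_j}.$$
For $0\le k\le r_j$, shifting this sum by $kh_j$ keeps it inside tower $j+1$. Thus $\langle U^{kh_j}e_{j,i},e_{j,i'}\rangle=(1-k/r_j)\delta_{ii'}$, and
$$\|(U^{kh_j}-I)\xi\|^2=\frac{k}{j^2}\|\xi\|^2\qquad(\xi\in H_j).\tag{6}$$
Set $n_j=jh_j$. By (6), both $U^{h_j}$ and $U^{n_j}$ tend strongly to $I$.

**Decay along $M$.** Let $X_k$ be the union of the levels of tower $k$. For $l>k$, let $I_l\subset[0,L_{l-1})$ index the levels of tower $l$ that make up $X_k$. Then
$$I_{l+1}=I_l+\{0,h_l,\dots,(r_l-1)h_l\}.$$

Suppose that $m\ge L_k$ and that $R^mX_k\cap X_k$ has positive measure. For large $l$ we have $I_l+m\subset[0,h_l)$, so $m\in I_l-I_l$. Take the least $l>k$ with $m\in I_l-I_l$. Since $m\ge L_k$, we have $l\ge k+2$. Hence
$$m=ch_{l-1}+d,\qquad |c|<r_{l-1},\quad |d|<L_{l-2},$$
with $d\in I_{l-1}-I_{l-1}$. Minimality gives $c\ne0$, and $m>0$ then gives $c>0$. By (5), $m\notin M$.

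So $U^mH_k\perp H_k$ for all $m\in M$ with $m\geq L_k$. It follows that $U^m\to0$ weakly along $M$.

**The cocycle.** Let $\xi_1=e_{1,0}$. Let $\xi_{j+1}$ be the normalized indicator of the union of the $s_j$ spacer levels added to form tower $j+1$. These vectors are orthonormal. Telescoping and (4) give
$$\|(U-I)\xi_{j+1}\|\le 2/\sqrt{s_j}\le2^{-j-1}/L_j.$$
Define
$$f=\sum_{j\ge1}(U-I)\xi_j,\qquad \eta_j=\xi_1+\dots+\xi_j\in H_j.$$
For $1\le n\le L_j$,
$$\|f_n-(U^n-I)\eta_j\|\le\sum_{l\ge j}n\,2^{-l-1}/L_l\le2^{-j}.$$
Since $\|\eta_j\|^2=j$, formula (6) gives
$$\|(U^{h_j}-I)\eta_j\|^2=1/j,\qquad\|(U^{n_j}-I)\eta_j\|^2=1.$$
Therefore $\|f_{h_j}\|\to0$ and $\|f_{n_j}\|\to1$.

The two remaining claims follow from the identity $(U-I)f_n=U^nf-f$.

First, any weak limit point $v$ of $(f_{n_j})$ satisfies $Uv=v$. Since $U^m\to0$ weakly along $M$, we get $v=0$. Thus $f_{n_j}\to0$ weakly.

Second, suppose that $(f_m)$ is bounded along an infinite subset of $M$. A weak limit point $v$ then satisfies $(U-I)v=-f$. This gives $f_{n_j}=v-U^{n_j}v\to0$ in norm, a contradiction. ∎

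Use this pair $(U,f)$ to define $T_A$. By part 1 of the proposition and formula (3), $T_A$ is rigid. By part 3 and Lemma 2, it mixes along $M$. So $T_A\in\mathcal R_M$.

By part 2,
$$\|U^{n_j}v-w+f_{n_j}\otimes a\|^2\longrightarrow\|v-w\|^2+|a|^2.$$
Formula (3) now shows that the Koopman operators of $T_A^{n_j}$ converge weakly to the operator $Q_A$ given by
$$Q_A|_{\mathcal L_a}=e^{-|a|^2/2}\,I.\tag{7}$$
In particular, $\ker(Q_A-I)=L^2(\Omega_A)$.

The sequence $(n_j)$ does not depend on $A$. Hence every isomorphism $\Phi$ from $T_A$ to $T_B$ satisfies $\Phi Q_A=Q_B\Phi$, and so maps $L^2(\Omega_A)$ onto $L^2(\Omega_B)$. Lemma 3 gives a group isomorphism $\theta$ with $\Phi\mathcal L_a=\mathcal L_{\theta a}$. By (7), $|\theta a|=|a|$.

Thus $A\simeq B$. Together with Lemma 1, this proves Theorem C for $\mathcal R_M$. ∎

## 4. Theorem C for $\mathcal M$

A mixing automorphism has no weak limit like (7), so here we identify the Gaussian factor by its spectrum. Consider the Riesz product
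$$\sigma=\prod_{j\ge1}\big(1+j^{-1/2}\cos(2\pi4^jt)\big)\qquad\text{on }\mathbb R/\mathbb Z.$$
Zygmund's theorem [8, Ch. V, §7] says that a Riesz product with frequency ratios at least $3$ and coefficients $|a_j|\le1$ is singular if $\sum a_j^2=\infty$. So $\sigma$ is singular.

If $n=\sum_j\varepsilon_j4^j$ is a finite sum with $\varepsilon_j\in\{0,\pm1\}$, then
$$\widehat\sigma(n)=\prod_{\varepsilon_j\ne0}\frac1{2\sqrt j}.$$
All other coefficients vanish. Hence $\widehat\sigma\ge0$, $\widehat\sigma(n)\to0$, and
$$\sum_n\widehat\sigma(n)^4=\prod_j\Big(1+\frac1{8j^2}\Big)<\infty.$$
It follows that $\sigma$ is continuous and that $\sigma^{*k}$ is absolutely continuous for every $k\ge2$.

Take
$$H=\{\xi\in L^2(\sigma):\xi(-t)=\overline{\xi(t)}\},\qquad (U\xi)(t)=e^{2\pi it}\xi(t),\qquad f=1.$$
Then $U^n\to0$ weakly, and
$$\|f_n\|^2=\sum_{0\le k,l<n}\widehat\sigma(k-l)\ge n.\tag{8}$$

**Membership in $\mathcal M$.** By Lemma 2, $T_A$ is mixing. The base $G_A$ is mixing of all orders, because
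$$\int\prod_k e^{iW(v_k)}\circ G_A^{m_k}=\exp\Big(-\tfrac12\Big\|\sum_kU^{m_k}v_k\Big\|^2\Big)$$
and the cross terms tend to zero as the gaps between the $m_k$ grow. Rudolph [9] proved that $k$-fold mixing passes to weakly mixing isometric extensions. So $T_A$ is mixing of all orders.

By the Rokhlin–Sinai theorem, functions with singular spectral measure are measurable with respect to the Pinsker factor. The functions $W(v)$ have singular spectral measures and generate $\Omega_A$, so $G_A$ has zero entropy. Compact group extensions preserve entropy. Thus $T_A\in\mathcal M$.

**The singular subspace.** For $a\ne0$, (3) and (8) show that the autocorrelations of $E(v,a)$ decay exponentially. So the spectrum on $\mathcal L_a$ is absolutely continuous.

In the Wiener chaos decomposition of $\mathcal L_0$, spectral measures on the $k$-th chaos are absolutely continuous with respect to $\sigma^{*k}$. Therefore the continuous singular subspace of $T_A$ is exactly the first chaos. Its real-valued elements are the variables $W(v)$.

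**Recovering $A$.** An isomorphism $\Phi$ from $T_A$ to $T_B$ preserves spectral measures and real-valuedness. Hence
$$\Phi W(v)=W(Vv)$$
for an orthogonal isomorphism $V:H\otimes K_A\to H\otimes K_B$. In particular, Lemma 3 applies.

Fix $a\in A$ and write $\Phi\chi_a=u\chi_b$, where $b=\theta a$. Applying $\Phi$ to $\chi_a\circ T_A^n=e^{iW(f_n\otimes a)}\chi_a$ gives
$$e^{iW(g_n)}\,(u\circ G_B^n)=u,\qquad\text{where } g_n=f_n\otimes b-V(f_n\otimes a).\tag{9}$$

Suppose that $|a|\ne|b|$. Then $\|g_n\|\ge\big||a|-|b|\big|\sqrt n\to\infty$. The unitary operators $D_nF=e^{iW(g_n)}(F\circ G_B^n)$ satisfy
$$\langle D_ne^{iW(v)},e^{iW(w)}\rangle=\exp\big(-\tfrac12\|U^nv-w+g_n\|^2\big)\to0.$$
So $D_n\to0$ weakly. This contradicts (9), which says that $D_nu=u\neq 0$.

Thus $\theta$ preserves lengths. Together with Lemma 1, this completes the proof of Theorem C. ∎

## 5. Proof of Theorem A

Choose positive reals $t_1,t_2,\dots$ that are linearly independent over $\mathbb Q$. For $\varepsilon\in\{0,1\}^{\mathbb N}$, let
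$$A_\varepsilon=\bigoplus_{k\ge1}\sqrt{2^{\varepsilon_k}t_k}\;\mathbb Q\ \subset\ \ell^2,$$
where only finitely supported vectors are taken. Applying (1) in each coordinate with $\varepsilon_k=1$ shows that all the groups $A_\varepsilon\oplus A_\varepsilon$ are isometric. So all the squares $T_{A_\varepsilon}\times T_{A_\varepsilon}$ are isomorphic.

The set $N_\varepsilon$ of squared lengths in $A_\varepsilon$ consists of the finite sums $\sum_k2^{\varepsilon_k}q_k^2t_k$ with $q_k\in\mathbb Q$. It contains $2^{\varepsilon_k}t_k$. It does not contain $2^{1-\varepsilon_k}t_k$, by linear independence and the irrationality of $\sqrt2$.

Thus, for $\varepsilon\ne\delta$, neither of $N_\varepsilon,N_\delta$ contains the other. By Theorem C, $T_{A_\varepsilon}\not\cong T_{A_\delta}$.

In the rigid case, suppose that a linear isometry intertwines the Koopman operator of $T_{A_\varepsilon}$ with that of $T_{A_\delta}$. It then intertwines $Q_{A_\varepsilon}$ with $Q_{A_\delta}$. Comparing eigenvalues in (7) gives $N_\varepsilon\subset N_\delta$, so $\varepsilon=\delta$. This excludes both spectral isomorphisms and factor maps between distinct members. ∎

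## 6. Proof of Theorem B

We use the following published result.

**Ketonen's theorem [7].** *Every countable commutative semigroup embeds in the semigroup of isomorphism types of countable Boolean algebras under direct product.*

By Stone duality, there are pairwise non-homeomorphic, compact, metrizable, zero-dimensional spaces $(Z_s)_{s\in\Sigma}$ such that $Z_s\sqcup Z_t$ is homeomorphic to $Z_{s+t}$. We may take them nonempty, by first adjoining a new identity to $\Sigma$ and then discarding it. We convert these spaces into Euclidean groups.

Let $Z$ be the disjoint union of three copies $Z_s^1,Z_s^2,Z_s^3$ of every $Z_s$. Let $\Gamma$ be the countable group of homeomorphisms of $Z$ generated by:

- the permutations of the three superscripts;
- for each pair $(s,t)$, one involution exchanging $Z_s^1\cup Z_t^2$ with $Z_{s+t}^3$.

Fix a probability measure $\mu$ of full support on $Z$. For a compact open set $Y\subset Z$, let $A(Y)$ consist of the families $(u_g)_{g\in\Gamma}$ of continuous functions $Z\to\mathbb Z$ such that:

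- every $u_g$ vanishes outside $Y$;
- only finitely many $u_g$ are nonzero;
- $\sum_gu_g=0$.

This is a countable subgroup of $\bigoplus_{g\in\Gamma}L^2_{\mathbb R}(Z,g_*\mu)$. For disjoint $Y,Y'$ and for $\gamma\in\Gamma$,
$$A(Y\sqcup Y')=A(Y)\oplus A(Y'),\qquad A(\gamma Y)\simeq A(Y).\tag{10}$$
The second isometry is given by $(u_g)_g\mapsto(u_{\gamma^{-1}g}\circ\gamma^{-1})_g$.

Call a subgroup $C$ of a Euclidean group $A$ a *summand* if $A=C+C'$ for some subgroup $C'$ orthogonal to $C$.

**Lemma 5.** *The map $V\mapsto A(V)$ is an order isomorphism from the clopen subsets of $Y$ onto the summands of $A(Y)$.*

*Proof.* Let $e$ be the identity of $\Gamma$. For $g\ne e$ and clopen $V\subset Y$, let $\rho_g(V)$ be the family equal to $1_V$ at $e$, to $-1_V$ at $g$, and to zero elsewhere. These elements generate $A(Y)$. They also show that $A(V)\subset A(V')$ exactly when $V\subset V'$. By (10), each $A(V)$ is a summand.

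Conversely, let $A(Y)=C\oplus C'$. Write $\rho_g(V)=v+w$ with $v\in C$ and $w\in C'$. For all $h$ and $z$, the integers $v_h(z)$ and $w_h(z)$ have sum in $\{0,\pm1\}$, so $v_h(z)w_h(z)\le0$. But
$$0=\langle v,w\rangle=\sum_h\int v_hw_h\,d(h_*\mu).$$
Continuity and full support force $v_hw_h=0$ everywhere. Hence $v_h=w_h=0$ for $h\notin\{e,g\}$, and $v_e=1_{V'}$ for some clopen $V'\subset V$. Since $\sum_hv_h=0$, we obtain
$$v=\rho_g(V'),\qquad w=\rho_g(V\setminus V').\tag{11}$$

Apply this to one fixed $g_0\ne e$ and to $V=Y$. We get a clopen set $Y_0$ with $\rho_{g_0}(Y_0)\in C$ and $\rho_{g_0}(Y\setminus Y_0)\in C'$.

For all clopen $V_1,V_2\subset Y$,
$$\langle\rho_g(V_1),\rho_{g_0}(V_2)\rangle\ge\mu(V_1\cap V_2).$$
Since $C\perp C'$, the set $V'$ in (11) is disjoint from $Y\setminus Y_0$, and $V\setminus V'$ is disjoint from $Y_0$. So $V'=V\cap Y_0$.

The projection onto $C$ therefore agrees with multiplication by $1_{Y_0}$ on all generators. Hence $C=A(Y_0)$. ∎

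Put $A_s=A(Z_s^1)$. By (10),
$$A_s\oplus A_t\simeq A(Z_s^1\cup Z_t^2)\simeq A(Z_{s+t}^3)\simeq A_{s+t}.$$
If $A_s\simeq A_t$, their ordered sets of summands are isomorphic. By Lemma 5, the Boolean algebras of clopen subsets of $Z_s$ and $Z_t$ are then isomorphic, so $s=t$.

By Theorem C, the automorphisms $T_s=T_{A_s}$ have the required properties. ∎

## 7. Flows

**Proposition 6.** *In both constructions, $T_A$ is the time-one map of a measure-preserving flow $\mathbf T_A$ such that $\mathbf T_{A\oplus B}\cong\mathbf T_A\times\mathbf T_B$, and $\mathbf T_A\cong\mathbf T_B$ exactly when $A\simeq B$.*

*Proof.* In both cases $U^n\to0$ weakly along a sequence, so the complexification of $U$ has no eigenvalues. Write it as $\int_{(-\pi,\pi)}e^{i\lambda}\,dP(\lambda)$. For $t\in\mathbb R$, set
$$U^t=\int e^{it\lambda}\,dP(\lambda),\qquad f_t=\Big(\int\frac{e^{it\lambda}-1}{e^{i\lambda}-1}\,dP(\lambda)\Big)f.$$
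Both multipliers are bounded on $(-\pi,\pi)$, locally uniformly in $t$. Both satisfy $m(-\lambda)=\overline{m(\lambda)}$, so the corresponding operators preserve the real space $H$. Moreover, $t\mapsto f_t$ is continuous, $f_1=f$, and $f_{s+t}=f_s+U^sf_t$.

Let $T_A^t$ be the automorphism of Section 2 built from the pair $(U^t,f_t)$. By (2), these form a continuous one-parameter group, and hence a flow. The isomorphisms of Lemma 1 do not depend on $t$, so they are isomorphisms of flows. Conversely, isomorphic flows have isomorphic time-one maps, and Theorem C applies. ∎

Applying Proposition 6 to the groups of Sections 5 and 6 shows that Thouvenot's problem also has a negative answer for flows, and that flows realize every countable commutative semigroup under the Cartesian product.
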